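\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Pl}{\mathcal P}
\newcommand{\Ql}{\mathcal Q}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\ba}{\mathbf a}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ct}{Ct}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Hyperfinite realizations of fixed point planar algebras]{Amenability and hyperfinite realizations of fixed point planar algebras}
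\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
Let $\Pl$ be the planar algebra of a weighted bipartite graph $\Ga$, and let $G$ be any group of automorphisms such that $\Pl^G$ is a subfactor planar algebra.
We show that the principal graph of $\Pl^G$ has the same norm as $\Ga$, and that $\Pl^G$ is amenable exactly when the closure of $G$ is.
We prove the converse of Popa's classification theorem for these planar algebras: $\Pl^G$ is amenable if and only if it is the standard invariant of a unique hyperfinite subfactor.
Otherwise, classifying its hyperfinite realizations is at least as hard as classifying ergodic transformations up to conjugacy.
\end{abstract}

\maketitle

\section*{Introduction and main results}

The standard invariant of an extremal finite index inclusion of II$_1$ factors is a subfactor planar algebra \cite{Jo99}.
A subfactor planar algebra $\Ql$ of modulus $\delta$ is amenable if its principal graph $\Ga(\Ql)$ has norm $\delta$.
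Popa's classification theorem states that two hyperfinite subfactors with the same amenable standard invariant are isomorphic; see \cite{Po94,Po99}, \cite[Section 4]{Po23} and also \cite{To21}.
It is natural to ask whether amenability is necessary for this uniqueness.

A weighted bipartite graph $(\Ga,\mu)$ defines a planar algebra $\Pl$ \cite{Jo00,Bu10}.
Many subfactor planar algebras are fixed point spaces $\Pl^G$ with $G<\Aut(\Pl)$, including diagonal and Bisch-Haagerup ones.
Brothier proved that $\Pl^G$ is amenable when $G$ is an amenable closed or countable discrete group \cite[Theorem A]{Br16}, and that it is not amenable when $\|\Ga\|<\delta$ \cite[Section 1.3]{Br16}.
Arano and Vaes studied closed subgroups of $\Aut(\Ga)$ through the tensor categories of totally disconnected groups \cite{AV16}.

In this article we characterize the amenability of $\Pl^G$ in terms of the group, of the graph, and of the hyperfinite subfactors that realize it.
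The group need not be closed, countable, unimodular or totally disconnected.
We write $\overline G$ for the closure of the image of $G$ in the permutation group of the vertices of $\Ga$.

\begin{letterthm}\label{theo:A}
Let $\Pl$ be the planar algebra of a weighted graph $(\Ga,\mu)$ of modulus $\delta$, and let $G<\Aut(\Pl)$ be any subgroup for which $\Ql=\Pl^G$ is a subfactor planar algebra.
Then $\|\Ga(\Ql)\|=\|\Ga\|$, and $\Ql$ is the standard invariant of a hyperfinite subfactor.
Moreover, the following conditions are equivalent.
\begin{enumerate}
\item $\Ql$ is amenable.
\item The locally compact group $\overline G$ is amenable.
\item $\|\Ga\|=\delta$.
\item Up to isomorphism, exactly one hyperfinite subfactor has standard invariant $\Ql$.
\item Every hyperfinite subfactor with standard invariant $\Ql$ has a non-trivial central sequence.
\end{enumerate}
\end{letterthm}

The implication $(2)\Rightarrow(1)$ contains \cite[Theorem A]{Br16}.
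Our second theorem describes how uniqueness fails.
Central sequences and the relative Connes invariant $\chi$ are recalled in Section \ref{sec:chi}.

\begin{letterthm}\label{theo:B}
Let $\Ql=\Pl^G$ be as in Theorem \ref{theo:A} and non-amenable.
Then $\Ql$ is the standard invariant of each of the following hyperfinite subfactors.
\begin{enumerate}
\item A subfactor all of whose central sequences are trivial.
\item For every countable abelian group $\La$, a subfactor $N\subset M$ with $\chi(N\subset M)\cong\La\times\widehat\La$.
\item For every ergodic measure preserving automorphism $T$ of a standard non-atomic probability space, a subfactor $N_T\subset M_T$. Two of these subfactors are isomorphic if and only if the transformations are conjugate.
\end{enumerate}
\end{letterthm}

Thus a fixed point planar algebra has either one hyperfinite realization or continuum many.
In the second case the classification problem contains the conjugacy problem of ergodic theory, which admits no classification by countable structures \cite{Hj01} and is not Borel \cite{FRW11}.

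We now compare with earlier work.
For closed subgroups of $\Aut(\Ga)$, the equivalence $(1)\Leftrightarrow(2)$ and the existence of one hyperfinite realization are covered by \cite{AV16}.
The equivalence $(2)\Leftrightarrow(3)$ is a form of known results on invariant transition operators \cite{SW90,SCW96}, and $(1)\Rightarrow(4)$ is Popa's theorem.
The previous non-uniqueness results known to us come from outer actions of discrete groups.
Jones showed that a non-amenable group has two outer actions on the hyperfinite factor that are not outer conjugate \cite{Jo83}.
Bisch, Nicoara and Popa obtained continuous families of subfactors with the same standard invariant from property (T) \cite{BNP07}.
Brothier and Vaes constructed uncountably many outer actions of every countable non-amenable group \cite[Theorem B]{BV15}.
They also proved the conclusion of Theorem \ref{theo:B}(3) for the Bisch-Haagerup planar algebras of $\Z/n\Z*\Z/m\Z$, with $n\geqslant2$ and $m\geqslant3$ prime \cite[Theorem A]{BV15}.
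Theorem \ref{theo:B}(3) extends this to every non-amenable fixed point planar algebra.

Our subfactors combine Wassermann's fixed point construction \cite{Wa88} with Connes-St\o rmer Bernoulli shifts \cite{Po06a}.
The crossed product by an auxiliary amenable group comes from \cite{BV15}.
In place of the malleable deformation used there, we use invariants defined directly from the inclusion, so that we never need to recover $G$ from the subfactor.
The computation of $\chi$ follows the method of Connes \cite{Co75}.
The last section uses ideas close to those of \cite{PSV20,Sp21}.

We do not know whether $(4)\Rightarrow(1)$ holds for every standard invariant.
In particular, the Temperley-Lieb-Jones planar algebras with $\delta>2$ are not covered; see Remark \ref{rem:TLJ}.

\section{Preliminaries and a criterion of amenability}

\subsection{Bipartite graph planar algebras}
We follow the conventions of \cite{Br16}.
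The graph $\Ga$ is countable, locally finite, connected and bipartite, and may have multiple edges.
Its vertex set is $V=V^+\sqcup V^-$.
A path $a$ has a source $s(a)$, a target $t(a)$ and an opposite path $\bar a$.
The weight is given by a function $\mu_V:V\to(0,\infty)$ through
$$\mu(v,w)=\mu_V(w)/\mu_V(v),\qquad \mu(a)=\mu(s(a),t(a)).$$
The weights of the edges starting at any given vertex add up to $\delta$.
Hence $\delta^{-1}\leqslant\mu(a)\leqslant\delta$ for every edge $a$, and $\Ga$ has bounded degree.

Let $H_n(v,w)$ be the Hilbert space with orthonormal basis the paths of length $n$ from $v$ to $w$.
The algebra $\Pl_n^\pm$ consists of the bounded families of operators on the spaces $H_n(v,w)$ with $v\in V^\pm$.
On matrix units, the right and left traces are
$$\tau_r(e_{a,b})=\delta_{a,b}\,\mu(a)e_{s(a)},\qquad \tau_l(e_{a,b})=\delta_{a,b}\,\mu(\bar a)e_{t(a)}.$$

Put $\mathcal G=U(\Pl_1^+)\rtimes\Aut(\Ga,\mu)$.
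An element $g\in\mathcal G$ is a permutation of $V$ preserving $V^\pm$ and $\mu$, together with unitaries $U_g:H_1(v,w)\to H_1(gv,gw)$ for $v\in V^+$.
We let $U_g$ act on $H_1(w,v)=\overline{H_1(v,w)}$ by the conjugate unitaries, and on longer paths by tensor products.
Then $g\mapsto\Ad U_g$ maps $\mathcal G$ onto $\Aut(\Pl)$ \cite[Section 3]{Bu10}.
For pointwise convergence, $\mathcal G$ is a second countable locally compact group in which vertex stabilizers are compact and open.

Replacing $G$ by the closure of its preimage in $\mathcal G$ does not change $\Pl^G$, and produces an extension of $\overline G$ by a compact group.
So from now on \emph{$G$ is a closed subgroup of $\mathcal G$ and $\Ql=\Pl^G$ is a subfactor planar algebra}.
The group $G$ is amenable if and only if $\overline G$ is.
Since $\Ql_0^\pm=\C$, it acts transitively on $V^+$ and on $V^-$.
We fix $o\in V^+$, write $G_v$ for the stabilizer of $v$, and put
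$$K=G_o,\qquad \Omega=\{g\in G: d(o,go)\leqslant2\}.$$
The set $\Omega$ is compact, open and symmetric. It generates $G$ because $\Ga$ is connected.

\begin{lem}\label{lem:transport}
Let $f$ be a $G$-invariant function on $V^+\times V$, supported on the pairs joined by a path of length $n$.
For every vertex $w_0$ with the parity of $n$,
$$\sum_w\mu(o,w)f(o,w)=\sum_v\mu(w_0,v)f(v,w_0).$$
\end{lem}

\begin{proof}
Let $x\in\Ql_n^+$ act on each non-zero $H_n(v,w)$ as the scalar $f(v,w)/\dim H_n(v,w)$.
The two sides are $\tau_r(x)$ and $\tau_l(x)$, which agree because $\Ql$ is spherical.
\end{proof}

\subsection{Central sequences and the relative Connes invariant}\label{sec:chi}
A \emph{subfactor} means an extremal finite index inclusion $N\subset M$ of separable II$_1$ factors.
A \emph{central sequence} is a bounded sequence $(x_n)$ in $N$ such that $\|[x_n,y]\|_2\to0$ for every $y\in M$.
It is \emph{trivial} if $\|x_n-\tau(x_n)\|_2\to0$.
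We say that a bounded sequence is \emph{asymptotically in} a subalgebra $D$ if $\|x_n-E_D(x_n)\|_2\to0$.

Let $\Aut(N\subset M)$ be the Polish group of automorphisms of $M$ that map $N$ onto $N$.
Put $\Int=\{\Ad w:w\in U(N)\}$, and let $\Ct$ consist of the $\theta$ such that $\|\theta(x_n)-x_n\|_2\to0$ for every central sequence.
Kawahigashi's invariant \cite{Ka93} is the group
$$\chi(N\subset M)=(\Ct\cap\overline{\Int})/\Int.$$
The group $\Aut(N\subset M)$ acts on it by conjugation, and $\Int$ acts trivially.

\subsection{A criterion of amenability}
We denote by $\ba$ the adjacency matrix of $\Ga$.

\begin{prop}\label{prop:norm}
We have $\|\Ga(\Ql)\|=\|\Ga\|$.
\end{prop}

\begin{proof}
For $k\in K$, put $\ba_k(v,w)=\Tr(U_k|_{H_1(v,w)})$ if $k$ fixes $v$ and $w$, and $\ba_k(v,w)=0$ otherwise.
The matrix $\ba_k$ is Hermitian, satisfies $|\ba_k(v,w)|\leqslant\ba(v,w)$, and equals $\ba$ when $k=1$.
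Decomposing $H_n(o,w)$ according to the vertices visited, we get $\Tr(U_k|_{H_n(o,w)})=\ba_k^n(o,w)$ whenever $kw=w$.
By transitivity, $\Ql_n^+$ is isomorphic to the space of $K$-fixed points of $\bigoplus_wB(H_n(o,w))$.
Integrating the character of this representation for the Haar probability measure gives
$$\dim\Ql_n^+=\int_K\sum_w|\ba_k^n(o,w)|^2\,dk=\int_K\ba_k^{2n}(o,o)\,dk.$$

The norm of a connected graph of bounded degree is the exponential growth rate of the number of loops at a vertex.
Thus $\|\Ga(\Ql)\|=\lim_n(\dim\Ql_n^+)^{1/2n}\leqslant\|\Ga\|$.

Now fix $m\geqslant1$.
Jensen's inequality for the spectral measure of $\ba_k$ at $o$ gives $\ba_k^{2mn}(o,o)\geqslant\ba_k^{2m}(o,o)^n$.
The function $k\mapsto\ba_k^{2m}(o,o)$ is continuous and non-negative, and the Haar measure has full support.
Therefore
$$\|\Ga(\Ql)\|^{2m}=\lim_n(\dim\Ql_{mn}^+)^{1/n}\geqslant\max_{k\in K}\ba_k^{2m}(o,o)\geqslant\ba^{2m}(o,o).$$
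Taking $2m$-th roots and letting $m\to\infty$ gives the reverse inequality.
\end{proof}

\begin{prop}\label{prop:kesten}
The group $G$ is amenable if and only if $\|\Ga\|=\delta$.
\end{prop}

\begin{proof}
Let $m$ be the left Haar measure with $m(K)=1$, and define the modular function by $m(Eg)=\Delta(g)m(E)$.
For $w\in V^+$, Lemma \ref{lem:transport} applied to the indicator function of the orbit of $(o,w)$ gives $\mu(o,w)|Kw|=\mu(w,o)|G_wo|$.
Hence $\mu(o,w)^2=m(G_w)$, that is, $\mu(o,go)=\Delta(g)^{-1/2}$.

Consider the right regular representation $(\rho(g)\xi)(h)=\Delta(g)^{1/2}\xi(hg)$ and the function $\omega(g)=\ba^2(o,go)\mu(o,go)$.
This function is non-negative and $K$-bi-invariant, has support $\Omega$, and has integral $\delta^2$.
Identify $\ell^2(V^+)$ with the $\rho(K)$-invariant vectors of $L^2(G)$.
Then $\rho(\omega)$ equals $\ba^2$ on this subspace and vanishes on its orthogonal complement.
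For a unit vector $\xi\in L^2(G)$ we have
$$\delta^2-\langle\rho(\omega)\xi,\xi\rangle=\frac12\int_\Omega\omega(g)\|\rho(g)\xi-\xi\|^2\,dg.$$
Since $\Omega$ generates $G$ and is a finite union of cosets $gK$, it follows that $\|\Ga\|^2=\|\rho(\omega)\|$ equals $\delta^2$ exactly when $\rho$ has almost invariant vectors.
By Hulanicki's theorem, this means that $G$ is amenable.
\end{proof}

\section{Construction of hyperfinite subfactors}

\subsection{Path algebras}
For $w\in V$, put $H_n(w)=\bigoplus_vH_n(v,w)$.
Let $\psi_{w,n}$ be the faithful state on $B(H_n(w))$ whose density acts on $H_n(v,w)$ as $\delta^{-n}\mu(w,v)$.
Define
$$A_n=\prod_wB(H_n(w)),$$
where $w$ runs through the vertices with the parity of $n$.
We embed $A_n$ in $A_{n+1}$ by acting on the first $n$ edges of a path.
Then $A_0'\cap A_n=\Pl_n^+$, and the copy of $\Pl_{n-1}^-$ obtained by adding a string on the left commutes with $A_1$.

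The conditional expectation $E_n:A_{n+1}\to A_n$ and the Jones projection $e_n\in A_{n+1}$ are given by
$$E_n(e_{ac,bd})=\delta^{-1}\mu(c)\delta_{c,d}\,e_{a,b},\qquad
e_n=\delta^{-1}\sum_{a,c,d}\sqrt{\mu(c)\mu(d)}\,e_{ac\bar c,\,ad\bar d}.$$
Here $c$ and $d$ are edges. In the second formula, $a$ has length $n-1$ and $s(c)=s(d)=t(a)$.
A direct computation gives, for $x\in A_n$ and $y\in A_{n+1}$,
\begin{equation}\label{eq:jones}
e_nxe_n=E_{n-1}(x)e_n,\qquad E_n(e_n)=\delta^{-2},\qquad ye_n=\delta^2E_n(ye_n)e_n.
\end{equation}

The group $G$ acts on $A_n$ by $\Ad U_g$.
The group $\R$ acts by the modular groups of the states $\psi_{w,n}$, that is, $e_{a,b}\mapsto\mu(s(b),s(a))^{it}e_{a,b}$.
These two actions commute with each other, with the embeddings and with the maps $E_n$.
Both fix $e_n$, and $\R$ acts trivially on $\Pl_n^+$.

\subsection{The fixed point tower}
Fix a countable amenable group $\La$ and a non-empty countable set $I_0$ on which it acts freely.
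Put $I=I_0\sqcup\N$, with $\La$ acting trivially on $\N$.
Let $(B_{w,0},\varphi_{w,0})$ be $M_2(\C)$ with its normalized trace.
For $n\geqslant1$, let $(B_{w,n},\varphi_{w,n})=(B(H_n(w)),\psi_{w,n})$.
Consider the infinite tensor product
$$(B,\varphi)=\overline{\bigotimes_{w\in V,\ n\geqslant0,\ i\in I}}(B_{w,n},\varphi_{w,n}).$$
We call its tensor factors \emph{legs}.

Three commuting state preserving actions are defined on $B$.
The automorphism $\alpha_g$, $g\in G$, sends the leg $(w,n,i)$ to the leg $(gw,n,i)$, by $\Ad U_g$ if $n\geqslant1$ and by the identity if $n=0$.
The automorphism $\gamma_s$, $s\in\La$, sends the leg $(w,n,i)$ to the leg $(w,n,si)$.
Finally, $\R$ acts by the modular group of $\varphi$.
Using the diagonal action of $G\times\R$, we define
$$L_0\subset L_1\subset L_2\subset\cdots,\qquad L_n=(B\ot A_n)^{G\times\R}.$$
By transitivity, the evaluation $x\mapsto x_w$ at a vertex $w$ with the parity of $n$ identifies $L_n$ with the algebra of $G_w$-fixed points in the centralizer of $\varphi\otimes\psi_{w,n}$.
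This state therefore defines a faithful normal trace $\tau$ on $L_n$, which does not depend on $w$.

We will use two families of self-adjoint unitaries, indexed by $i\in I$.
The element $\epsilon_i\in L_0$ has as component at $v$ the matrix $\operatorname{diag}(1,-1)$ in the leg $(v,0,i)$.
The element $\Sigma_i\in L_1$ has as component at $w$ the flip between the leg $(w,1,i)$ and $B(H_1(w))$.

The next lemma is a version of the Hewitt-Savage law.

\begin{lem}\label{lem:HS}
Let $(B,\varphi)$ be any infinite tensor product of matrix algebras with faithful states, and let $\mathcal U$ be a set of unitaries in the centralizer of $\varphi$.
Suppose that for every finite set $F$ of legs, some $u\in\mathcal U$ conjugates the algebra of $F$ into the algebra of the remaining legs.
Then $\mathcal U'\cap B=\C$.
\end{lem}

\begin{proof}
Let $x\in\mathcal U'\cap B$, and take $x_0$ supported on a finite set $F$ with $\|x-x_0\|_\varphi<\varepsilon$.
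For $u$ as in the statement, $\|x_0-ux_0u^*\|_\varphi<2\varepsilon$.
By independence, the left hand side equals $\sqrt2\,\|x_0-\varphi(x_0)\|_\varphi$.
Letting $\varepsilon\to0$ shows that $x$ is a scalar.
\end{proof}

\begin{prop}\label{prop:tower}
The inclusion $L_0\subset L_1$ is a hyperfinite subfactor with Jones tower $(L_n)$ and Jones projections $1\otimes e_n$.
We have $L_0'\cap L_n=1\otimes\Ql_n^+$ and $L_1'\cap L_n=1\otimes\Ql_{n-1}^-$, and the standard invariant is $\Ql$.
\end{prop}

\begin{proof}
\emph{Factoriality.}
Let $B^w$ be the algebra of $G_w$-fixed points in the centralizer of $\varphi$.
Take a finite $G_w$-invariant set $W$ of pairs $(v,n)$ and a finitely supported permutation $\pi$ of $I$.
The unitary that permutes the legs by $(v,n,i)\mapsto(v,n,\pi i)$ for $(v,n)\in W$ belongs to $B^w$.
Since the orbits of $G_w$ on $V$ are finite, Lemma \ref{lem:HS} gives
\begin{equation}\label{eq:irr}
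(B^w)'\cap B=\C.
\end{equation}
In particular $L_0\cong B^o$ is a factor.
If $n\geqslant1$ and $z$ is central in $L_n$, then $z_w$ commutes with $B^w\otimes1$, so $z_w\in1\otimes B(H_n(w))$.
It also commutes with the flip between a leg $(w,n,i)$ and $B(H_n(w))$, so it is a scalar.
The $\epsilon_i$ show that $L_n$ is infinite dimensional, so it is a II$_1$ factor.
By Takesaki's theorem, it is the range of a conditional expectation of the injective algebra $B\otimes B(H_n(w))$.
Hence it is hyperfinite \cite{Co76}.

\emph{The Jones tower.}
We still write $E_n$ and $e_n$ for $\id\otimes E_n$ and $1\otimes e_n$.
By equivariance, $E_n$ maps $L_{n+1}$ onto $L_n$.
For $x\in L_n$, let $f(v,w)$ be the sum of the $\varphi(x_{a,a})$ over the paths $a$ of length $n$ from $v$ to $w$.
This function is $G$-invariant, so Lemma \ref{lem:transport} gives
\begin{align*}
\tau(x)&=\delta^{-n}\sum_v\mu(w_0,v)f(v,w_0)\\
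&=\delta^{-n}\sum_w\mu(o,w)f(o,w)=\varphi\big((E_0\circ\cdots\circ E_{n-1}(x))_o\big).
\end{align*}
Thus the inclusions and the expectations preserve the traces.
The identities \eqref{eq:jones} hold after tensoring with $B$.
The last one shows that the linear span of $L_ne_nL_n$ is a two-sided ideal of $L_{n+1}$, so it equals $L_{n+1}$.
Together with the first two identities, this characterizes $L_{n+1}$ as the basic construction of $L_{n-1}\subset L_n$, with index $\delta^2$ \cite[Proposition 1.2]{PP88}.

\emph{Relative commutants.}
Let $x\in L_0'\cap L_n$.
Its entries satisfy $y_{s(a)}x_{a,b}=x_{a,b}y_{s(b)}$ for all $y\in L_0$.
If $s(a)=s(b)$, then $x_{a,b}$ is a scalar by \eqref{eq:irr}.

Suppose that $v=s(a)$ differs from $v'=s(b)$.
Then $x_{a,b}$ is fixed by the $\|\cdot\|_\varphi$-isometries $y\mapsto(\epsilon_i)_v\,y\,(\epsilon_i)_{v'}$.
An element supported on finitely many legs is orthogonal to its image under all but finitely many of these isometries.
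Approximating $x_{a,b}$ by such elements gives $x_{a,b}=0$.
Hence $L_0'\cap L_n=1\otimes(\Pl_n^+)^G=1\otimes\Ql_n^+$, with its normalized planar trace.

Clearly $1\otimes\Ql_{n-1}^-\subset L_1'\cap L_n$.
Equality follows from Frobenius reciprocity and the rotation of $\Ql$, which give
$$\dim(L_1'\cap L_n)=\dim(L_0'\cap L_{n-1})=\dim\Ql_{n-1}^+=\dim\Ql_{n-1}^-.$$
We have identified the higher relative commutants, with their traces and Jones projections, with those of $\Ql$.
By sphericality, the expectation of $e_1$ onto $L_1'\cap L_2$ is $\delta^{-2}$, so the inclusion is extremal \cite[Corollary 4.5]{PP86}.
These data determine the planar algebra \cite[Theorem 4.2.1]{Jo99}.
\end{proof}

\subsection{Crossed products}\label{sec:crossed}
The action $\gamma\otimes\id$ of $\La$ preserves each $L_n$ and fixes $1\otimes\Ql_n^+$ pointwise. We denote it by $\gamma$.
Let $(D,\tau)$ be a separable hyperfinite tracial von Neumann algebra.
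Let $\beta$ be a trace preserving action of $\La$ on $D$ which is properly outer and ergodic on the center $Z(D)$.
We allow the case where $\La$ is trivial and $D=\C$.
Using the action $\gamma\otimes\beta$, with canonical unitaries $u_s$, put
\begin{equation}\label{eq:NM}
N=(L_0\ot D)\rtimes\La\ \subset\ M=(L_1\ot D)\rtimes\La.
\end{equation}

\begin{prop}\label{prop:crossed}
The inclusion \eqref{eq:NM} is a hyperfinite subfactor with standard invariant $\Ql$.
\end{prop}

\begin{proof}
Put $\widetilde L_n=(L_n\ot D)\rtimes\La$. This algebra is hyperfinite because $\La$ is amenable.
Proper outerness gives $D'\cap\widetilde L_n=L_n\ot Z(D)$.
Since $\beta$ is ergodic on $Z(D)$, it follows that $\widetilde L_n$ is a factor, and that
$$\widetilde L_j'\cap\widetilde L_n=\big((L_j'\cap L_n)\ot Z(D)\big)^\La=L_j'\cap L_n\qquad(j=0,1).$$
The identities \eqref{eq:jones} extend to the algebras $\widetilde L_n$, so these form a Jones tower as before.
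Now apply Proposition \ref{prop:tower}.
\end{proof}

\section{Central sequences}

\subsection{Spectral gap}
The following proposition is where non-amenability enters.

\begin{prop}\label{prop:gap}
Assume that $G$ is non-amenable, and let $(x_n)$ be a bounded sequence in the factor $N$ of \eqref{eq:NM}.
\begin{enumerate}
\item If $\|[x_n,\Sigma_i]\|_2\to0$ for every $i\in\N$, then $(x_n)$ is asymptotically in $D\rtimes\La$.
\item If $\|[x_n,y]\|_2\to0$ for every $y\in L_1$, then $(x_n)$ is asymptotically in $D$.
\end{enumerate}
\end{prop}

\begin{proof}
Proof of (1).
Let $\mathcal F$ be the set of non-empty finite subsets of $V$.
Their stabilizers in $G$ are compact, so $\ell^2(\mathcal F)$ embeds in a multiple of the regular representation.
Since $G$ is non-amenable and generated by $\Omega$, there is $c>0$ such that
\begin{equation}\label{eq:gap}
\sup_{g\in\Omega}\|g\xi-\xi\|^2\geqslant c\|\xi\|^2\qquad\text{for all }\xi\in\ell^2(\mathcal F).
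\end{equation}

Put $\widetilde B=(B\ot D)\rtimes\La$, with its natural state $\widetilde\varphi$.
Extend $\alpha$ to $\widetilde B$ by the identity on $D\rtimes\La$.
We view $N\subset M$ inside $\widetilde B\ot A_1$.
For $w\in V^-$, the evaluation $x\mapsto x_w$ is a trace preserving embedding of $M$ in the centralizer of $\widetilde\varphi\otimes\psi_{w,1}$.
An element $x\in N$ has components $x_v\in\widetilde B$, $v\in V^+$, which satisfy
$$\alpha_g(x_v)=x_{gv},\qquad x_w=\sum_vx_v\otimes q_v.$$
Here $q_v$ is the projection of $H_1(w)$ onto $H_1(v,w)$.

Fix a set $J\subset\N$ with $r$ elements.
Let $B_J$ be generated by the legs $(v,n,i)$ with $i\in J$.
For $v\in V$, let $B(v)$ be generated by the legs $(v,n,i)$ with $i\notin J$.
Since $\La$ fixes $J$ pointwise, $\widetilde B=B_J\ot\widetilde B_0$, where
$$L^2(\widetilde B_0)=\Big(\bigotimes_{v\in V}L^2(B(v))\Big)\otimes L^2(D\rtimes\La).$$
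For a finite set $S\subset V$, let $\Pi_S$ be the projection onto the span of the tensors whose factor at $v$ is orthogonal to $1$ for $v\in S$ and equal to $1$ for $v\notin S$.
We extend $\Pi_S$ by the identity on $L^2(B_J)$ and on $L^2(B(H_1(w)))$.
These projections have sum $1$ and satisfy $\alpha_g\Pi_S=\Pi_{gS}\alpha_g$.

Take $x\in N$ with $\|x\|\leqslant1$, and put
$$\eta=\max_{i\in J}\|[x,\Sigma_i]\|_2,\qquad p_v(S)=\|\Pi_Sx_v\|^2\quad(S\in\mathcal F).$$
Then $p_{gv}(gS)=p_v(S)$. We will show that $p_v$ changes little when $v$ moves by two steps.

Fix $w\in V^-$ and a function $f:\mathcal F\to[-1,1]$, and put $\Pi_f=\sum_Sf(S)\Pi_S$.
Let $v$ be adjacent to $w$ and put $\lambda=\psi_{w,1}(q_v)$, so that $\lambda\geqslant\delta^{-2}$.
Then
\begin{equation}\label{eq:g1}
\langle\Pi_fq_vx_w,x_w\rangle=\lambda\sum_Sf(S)p_v(S).
\end{equation}
For $i\in J$, let $\Sigma=(\Sigma_i)_w$.
Left and right multiplication by $\Sigma$ are unitaries that commute with $\Pi_f$, because they act on other tensor factors.
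Moreover $\Sigma q_v\Sigma=q_v^i$, where $q_v^i$ is the copy of $q_v$ in the leg $(w,1,i)$.
So replacing $x_w$ by $\Sigma x_w\Sigma$ in the left hand side of \eqref{eq:g1} turns it into $\langle\Pi_fq_v^ix_w,x_w\rangle$.
Since $\|\Sigma x_w\Sigma-x_w\|_2\leqslant\eta$, we get
\begin{equation}\label{eq:g2}
\big|\langle\Pi_fq_vx_w,x_w\rangle-\langle\Pi_fq_v^ix_w,x_w\rangle\big|\leqslant2\eta.
\end{equation}

The projections $q_v^i$, $i\in J$, are independent and have mean $\lambda$.
Their average $b$ thus satisfies $\|b-\lambda\|_2\leqslant r^{-1/2}$.
As $b$ and $x_w$ lie in the centralizer, also $\|(b-\lambda)x_w\|_2\leqslant r^{-1/2}$.
Averaging \eqref{eq:g2} over $J$ and using \eqref{eq:g1}, we obtain
$$\Big|\sum_Sf(S)p_v(S)-\langle\Pi_fx_w,x_w\rangle\Big|\leqslant\delta^2(2\eta+r^{-1/2}).$$
The inner product does not depend on the neighbor $v$ of $w$, and $f$ is arbitrary.
Hence
$$\|p_{go}-p_o\|_1\leqslant2\delta^2(2\eta+r^{-1/2})\qquad(g\in\Omega).$$
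Apply \eqref{eq:gap} to $\xi=\sqrt{p_o}$, noting that $\|g\xi-\xi\|^2\leqslant\|p_{go}-p_o\|_1$. This gives
$$\|x_o-\Pi_\emptyset x_o\|^2=\|p_o\|_1\leqslant2c^{-1}\delta^2(2\eta+r^{-1/2}).$$

The range of $\Pi_\emptyset$ is $L^2(B_J)\otimes L^2(D\rtimes\La)$.
For two disjoint sets $J,J'\subset\N$ with $r$ elements, the product of the two projections $\Pi_\emptyset$ is the projection onto $L^2(D\rtimes\La)$.
So if $\|x_n\|\leqslant1$ and $(x_n)$ satisfies the hypothesis of (1), then
$$\limsup_n\|x_n-E_{D\rtimes\La}(x_n)\|_2^2\leqslant8c^{-1}\delta^2r^{-1/2}.$$
It remains to let $r\to\infty$.

Proof of (2).
By (1), we may assume that $x_n\in D\rtimes\La$.
Fix $i\in I_0$.
For $s\neq1_\La$ we have $\|\epsilon_i-\gamma_s(\epsilon_i)\|_2^2=\|\epsilon_i-\epsilon_{si}\|_2^2=2$.
Expanding in Fourier series, we get $\|[\epsilon_i,y]\|_2^2=2\|y-E_D(y)\|_2^2$ for all $y\in D\rtimes\La$, and (2) follows.
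\end{proof}

\subsection{Proof of Theorem \ref{theo:A}}

\begin{proof}[Proof of Theorem \ref{theo:A} and of Theorem \ref{theo:B}(1)]
The equality of norms is Proposition \ref{prop:norm}.
Together with Proposition \ref{prop:kesten}, it shows that (1), (2) and (3) are equivalent.
Proposition \ref{prop:tower} provides a hyperfinite realization, so (1) implies (4) by Popa's theorem.

Let $R$ be the hyperfinite II$_1$ factor.
If (4) holds, every hyperfinite realization $N\subset M$ is isomorphic to $N\ot R\subset M\ot R$. This gives (5).

Finally, suppose that $G$ is non-amenable, and take $\La$ trivial and $D=\C$.
By Proposition \ref{prop:gap}, all central sequences of $L_0\subset L_1$ are trivial.
This proves Theorem \ref{theo:B}(1) and shows that (5) implies (2).
\end{proof}

\subsection{Computation of the relative Connes invariant}\label{sec:computation}
For the rest of the proofs, $G$ is non-amenable.

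A \emph{model action} of $\La$ is a faithful action of the form $\beta=\bigotimes_{k\geqslant1}\Ad\pi_k$ on $R=\overline\bigotimes_kM_{d_k}(\C)$, where the $\pi_k$ are unitary representations of dimension $d_k\geqslant2$, each occurring infinitely often.
A model action is outer, because each $\beta_s\neq\id$ moves a central sequence of $R$.
Let $F_n$ be the tensor product of the first $n$ legs of $R$, and let $R_n$ be that of the remaining legs.
Then $R_n$ is equivariantly isomorphic to $R$.
The unitaries that permute legs carrying the same representation are $\La$-invariant, so Lemma \ref{lem:HS} gives
\begin{equation}\label{eq:tail}
(R_n^\La)'\cap R_n=\C.
\end{equation}

Assume now that $\La$ is abelian.
It has a model action: use the representations $1\oplus\xi$, with $\xi$ in a countable dense subset of $\widehat\La$.
Fix any model action, and consider \eqref{eq:NM} with $D=R$.
For $s\in\La$, let $\kappa_s$ be the automorphism that equals $\gamma_s\otimes\id$ on $L_1\ot R$ and fixes every $u_t$.
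For $\xi\in\widehat\La$, let $\kappa^\xi$ be the automorphism that fixes $L_1\ot R$ pointwise and sends $u_t$ to $\xi(t)u_t$.
The next theorem implies Theorem \ref{theo:B}(2).

\begin{theo}\label{theo:chi}
The map $(s,\xi)\mapsto\kappa_s\kappa^\xi$ induces an isomorphism of $\La\times\widehat\La$ onto $\chi(N\subset M)$.
\end{theo}

\begin{proof}
\emph{Step 1: eigenspaces.}
Put $R_n(\xi)=\{x\in R_n:\beta_s(x)=\xi(s)x\text{ for all }s\}$.
Let $\Xi$ be the set of $\xi$ with $R_n(\xi)\neq0$; it does not depend on $n$.
For $\xi\in\Xi$, polar decomposition gives a non-zero partial isometry $v\in R_n(\xi)$.
Its supports lie in $R_n^\La$, which is a II$_1$ factor by \eqref{eq:tail}.
A suitable finite sum $\sum_ja_jvb_j$, with partial isometries $a_j,b_j\in R_n^\La$, is therefore a unitary of $R_n(\xi)$.
It follows that $\Xi$ is a subgroup of $\widehat\La$.
The spaces $R_n(\xi)$ span a dense subalgebra of $R_n$.
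Since $\beta$ is faithful, $\Xi$ is dense in $\widehat\La$.

\emph{Step 2: the map is well defined and injective.}
The automorphisms $\kappa_s\kappa^\xi$ form an action of $\La\times\widehat\La$.
They fix $R$ pointwise, so they belong to $\Ct$ by Proposition \ref{prop:gap}.
If $\xi\in\Xi$ and $v_n\in R_n(\xi)$ are unitaries, then $\Ad v_n^*\to\kappa^\xi$.
By density, $\kappa^\xi\in\overline{\Int}$ for all $\xi\in\widehat\La$.
The unitaries $\pi_1(s)\otimes\cdots\otimes\pi_n(s)\in F_n$ are $\La$-invariant, and the inner automorphisms they define converge to $\Ad(u_s)\kappa_s^{-1}$.
Hence $\kappa_s\in\overline{\Int}$.

Suppose that $\kappa_s\kappa^\xi=\Ad w$ with $w\in U(N)$.
Then $w\in R'\cap N=L_0$.
Also $w$ commutes with $\Sigma_i$ for $i\in\N$, so $w\in R\rtimes\La$ by Proposition \ref{prop:gap}(1).
Thus $w$ is a scalar, and $s$ and $\xi$ are trivial.

\emph{Step 3: reduction to an automorphism of $R$.}
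Let $\theta\in\Ct\cap\overline{\Int}$, and write $\theta=\lim_n\Ad w_n$ with $w_n\in U(N)$.
As $m,n\to\infty$, the unitaries $w_m^*w_n$ asymptotically commute with $M$.
By Proposition \ref{prop:gap}, their distance to $R$, and hence to $U(R)$, tends to $0$.
Passing to a subsequence, choose $r_n\in U(R)$ with $\|w_n^*w_{n+1}-r_n\|_2\leqslant2^{-n}$.

Put $v_n=r_1\cdots r_{n-1}$.
Then $(w_nv_n^*)$ is a Cauchy sequence, with limit $w\in U(N)$, and $\Ad(w^*)\theta=\lim_n\Ad v_n$.
Replacing $\theta$ by $\Ad(w^*)\theta$, we may assume that $\theta$ fixes $L_1$ pointwise.
It then preserves $L_1'\cap N$, which equals $R$ by Proposition \ref{prop:gap}.
Put $\rho=\theta|_R$.

\emph{Step 4: up to an inner automorphism, $\rho$ is some $\beta_s$.}
Every sequence of unitaries $y_n\in R_n^\La$ is central for $N\subset M$.
Hence there is an $n$ such that $\|\rho(y)-y\|_2\leqslant1/2$ for all $y\in U(R_n^\La)$.
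Let $x$ be the element of minimal $2$-norm in the closed convex hull of the elements $\rho(y)y^*$.
Then $x\neq0$ and $\rho(y)x=xy$ for all $y\in R_n^\La$.

Let $(f_{ij})$ be matrix units of $F_n$.
Replacing $x$ by a non-zero $\rho(f_{1i})xf_{j1}$, we may assume that $x=\rho(f_{11})xf_{11}$.
By \eqref{eq:tail}, $x^*x\in F_n$.
After rescaling, we thus have $x^*x=f_{11}$ and $xx^*=\rho(f_{11})$.
The unitary $\sum_i\rho(f_{i1})xf_{1i}$ implements $\rho$ on $F_n\otimes R_n^\La$.
After perturbing $\theta$ by this unitary of $R$, we may assume that $\rho$ fixes $F_n\otimes R_n^\La$ pointwise. In particular $\rho(R_n)=R_n$.

A unitary $v\in R_n(\xi)$ normalizes $R_n^\La$, so $v^*\rho(v)$ is a scalar $c(\xi)$ by \eqref{eq:tail}.
Since $R_n(\xi)=R_n^\La v$, the automorphism $\rho$ acts on $R_n(\xi)$ as $c(\xi)$, and $c$ is a character of $\Xi$.
If $\xi_j\to1$ in $\Xi$, then any unitaries $v_j\in R_{n+j}(\xi_j)$ form a central sequence for $N\subset M$.
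Since $\theta\in\Ct$, we get $c(\xi_j)\to1$.
So $c$ extends to a continuous character of $\widehat\La$.
By Pontryagin duality there is an $s\in\La$ with $c(\xi)=\xi(s)$ for all $\xi\in\Xi$.
Then $\rho=\beta_s$ on $R_n$.
After one more perturbation, by a unitary of $F_n$, we have $\rho=\beta_s$ on $R$.

\emph{Step 5: conclusion.}
The automorphism $\kappa_s\Ad(u_s^*)\theta$ now fixes $L_1\ot R$ pointwise.
Since $(L_1\ot R)'\cap M=\C$, it multiplies each $u_t$ by a scalar, so it equals some $\kappa^\xi$.
This proves surjectivity.
\end{proof}

\section{Subfactors associated to ergodic transformations}

\subsection{The construction}
Let $\La_0=\Z[1/2]$ and $\La=\La_0\rtimes\Z$, where the generator of $\Z$ acts by multiplication by $2$.
This group is solvable and residually finite.
Fix a model action $\beta$ of $\La$ on $R$, built from the regular representations of its non-trivial finite quotients and from the trivial representation of dimension two.
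Let $R_{\mathrm{triv}}\subset R$ be the hyperfinite II$_1$ factor generated by the legs that carry the latter representation.

Let $T$ be an ergodic measure preserving automorphism of a standard non-atomic probability space $(X,\nu)$, and put $C=L^\infty(X,\nu)$.
Let $\La$ act on $C$ through its quotient $\Z$ by $T$, and diagonally on $D=R\ot C$.
This action is properly outer and ergodic on the center.
We denote the resulting inclusion \eqref{eq:NM} by $N_T\subset M_T$.
By Proposition \ref{prop:crossed}, it is a hyperfinite subfactor with standard invariant $\Ql$.
Conjugate transformations clearly give isomorphic subfactors.

Consider also the subfactor
$$N_*=(L_0\ot R)\rtimes\La_0\ \subset\ M_*=(L_1\ot R)\rtimes\La_0,$$
which does not depend on $T$.
The generator of $\Z$ induces an automorphism $\zeta$ of this inclusion, and
$$N_T=(N_*\ot C)\rtimes\Z,\qquad M_T=(M_*\ot C)\rtimes\Z.$$
The canonical unitary $u$ satisfies $(uyu^*)(Tx)=\zeta(y(x))$ for $y\in M_*\ot C$.
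Since $T$ is aperiodic, the relative commutants of $C$ in $N_T$ and $M_T$ are $N_*\ot C$ and $M_*\ot C$.

\begin{lem}\label{lem:degree}
There is a Borel homomorphism $\ell:\Aut(N_*\subset M_*)\to\Z$ which vanishes on $\Int$ and satisfies $\ell(\zeta)=1$.
\end{lem}

\begin{proof}
The restriction of $\beta$ to $\La_0$ is a model action.
So Theorem \ref{theo:chi} gives $\chi(N_*\subset M_*)=\La_0\times\widehat\La_0$.
The group $\widehat\La_0$ is divisible, while $\La_0$ has no non-zero divisible subgroup.
Thus $\widehat\La_0$ is the largest divisible subgroup of $\chi(N_*\subset M_*)$.
Every $\theta\in\Aut(N_*\subset M_*)$ therefore induces an automorphism of the quotient $\Z[1/2]$, which is multiplication by $\pm2^{\ell(\theta)}$ for a unique integer $\ell(\theta)$.

The map $\ell$ is a homomorphism that vanishes on $\Int$.
We have $\ell(\zeta)=1$ because $\zeta\kappa_s\zeta^{-1}=\kappa_{2s}$.
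Fix a non-zero $s\in\La_0$.
Then $\ell(\theta)=n$ if and only if $\theta\kappa_s\theta^{-1}$ has the form $\Ad(w)\kappa_{\pm2^ns}\kappa^\xi$ with $w\in U(N_*)$ and $\xi\in\widehat\La_0$.
So the level sets of $\ell$ are analytic. As they form a countable partition, they are Borel.
\end{proof}

Call a central sequence $(x_n)$ \emph{hypercentral} if $\|[x_n,y_n]\|_2\to0$ for every central sequence $(y_n)$.

\begin{lem}\label{lem:hyper}
A central sequence of $N_T\subset M_T$ is hypercentral if and only if it is asymptotically in $C$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:gap}, every central sequence is asymptotically in $R\ot C$.
This shows that the condition is sufficient.

Conversely, let $(x_n)$ be hypercentral.
Since it asymptotically commutes with each $F_k$, we may assume that $x_n\in R_{k_n}\ot C$ for some $k_n\to\infty$.
By \eqref{eq:tail}, $E_C(x_n)$ lies in the closed convex hull of the conjugates of $x_n$ under $U(R_{k_n}^\La)$.
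So there are $y_n\in U(R_{k_n}^\La)$ with $\|[x_n,y_n]\|_2\geqslant\frac12\|x_n-E_C(x_n)\|_2$.
The sequence $(y_n)$ is central, so the left hand side tends to $0$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:B}}
It remains to show that the subfactor determines the transformation.
Suppose that $T_1$ and $T_2$, acting on $(X_1,\nu_1)$ and $(X_2,\nu_2)$, give isomorphic subfactors.
We identify both with one inclusion $N\subset M$, and write $C_1,C_2$ and $u_1,u_2$ for the corresponding subalgebras and unitaries.

We use the following case of Popa's intertwining theorem \cite[Theorem 2.1 and Corollary 2.3]{Po06b}.
If $A,A'\subset N$ are abelian von Neumann subalgebras and $\|y-E_{A'}(y)\|_2\leqslant1/2$ for all $y\in U(A)$, then $vA\subset A'v$ for some non-zero $v\in N$.

\begin{lem}\label{lem:conj}
There is a non-zero partial isometry $v\in N$ such that $v^*v$ commutes with $C_1$, $vv^*$ commutes with $C_2$, and $vC_1v^*=C_2vv^*$.
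\end{lem}

\begin{proof}
Choose a Rokhlin tower for $T_1$ of height $n$ whose complement has measure at most $1/n$.
Let $C_{1,n}\subset C_1$ consist of the functions that are constant along the columns of the tower.
For $y\in C_{1,n}$, the function $y\circ T_1-y$ is supported on a set of measure at most $2/n$.
Hence every sequence of unitaries $y_n\in C_{1,n}$ is central.
By Lemma \ref{lem:hyper}, applied to both descriptions of $N\subset M$, it is hypercentral and therefore asymptotically in $C_2$.
So for some $n$, every unitary of $C_{1,n}$ is within $1/2$ of $C_2$.

Popa's theorem gives $v_0\neq0$ with $v_0C_{1,n}\subset C_2v_0$.
We have $v_0p\neq0$ for some $p$ which is the indicator function of a level of the tower or of its complement.
Since $C_1p=C_{1,n}p$, the element $\xi_0=v_0p$ satisfies $\xi_0C_1\subset C_2\xi_0$.

Let $\mathcal A$ be the abelian von Neumann algebra on $L^2(N)$ generated by the left action of $C_2$ and the right action $C_1^{\mathrm{op}}$ of $C_1$.
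On the closure of $\mathcal A\xi_0$, the algebra $C_2$ has a cyclic vector, so it is maximal abelian.
The support $z\in\mathcal A$ of $\xi_0$ thus satisfies $\mathcal Az=C_2z$.

Consider the supremum of all projections $z\in\mathcal A$ with this property.
It commutes with the left action of the normalizer of $C_2$ and with the right action of the normalizer of $C_1$.
Each of these normalizers generates the factor $N$, so the supremum is $1$.
By symmetry, there is also a non-zero projection $z'\in\mathcal A$ with $\mathcal Az'=C_1^{\mathrm{op}}z'$.
Choose $z$ as above with $zz'\neq0$, and a non-zero vector $\xi\in zz'L^2(N)$.

For every self-adjoint $a\in C_1$ there is a self-adjoint $b\in C_2$ with $b\xi=\xi a$, and conversely.
Let $\xi=v|\xi|$ be the polar decomposition.
Its uniqueness and the identity $e^{itb}\xi e^{-ita}=\xi$ give $bv=va$.
Hence $v$ has the required properties.
\end{proof}

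\begin{proof}[Proof of Theorem \ref{theo:B}(3)]
Take $v$ as in Lemma \ref{lem:conj}, and put $p=v^*v\in N_*\ot C_1$ and $q=vv^*\in N_*\ot C_2$.
Multiplying $v$ on the right by a partial isometry of $N_*\ot C_1$, we may assume that $p=e\otimes1_{Y_1}$.
Here $e\in R_{\mathrm{triv}}$ is a non-zero projection and $Y_1\subset X_1$ has positive measure.
Let $1_{Y_2}$ be the central support of $q$ in $N_*\ot C_2$.
The isomorphism $\Ad v:C_1p\to C_2q$ comes from a non-singular isomorphism $\Phi:Y_1\to Y_2$.

Since $N_*$ is a factor, the spectral measure class of the $C_1p$-bimodule $L^2(pNp)$ is that of the orbit relation of $T_1$ restricted to $Y_1$.
The same holds for $q$, $T_2$ and $Y_2$.
So $\Phi$ is an orbit equivalence between the restricted relations.
By ergodicity, it multiplies the measure by a constant.
As $\Ad v$ preserves the trace, the center valued trace of $q$ is then constant on $Y_2$.
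Multiplying $v$ on the left by a unitary of $N_*\ot C_2$, we may assume that $q=f\otimes1_{Y_2}$ with $f\in R_{\mathrm{triv}}$.

The factor $R_{\mathrm{triv}}$ is a tensor factor of both $N_*$ and $M_*$, and $\zeta$ acts trivially on it.
Isomorphisms $eR_{\mathrm{triv}}e\cong R_{\mathrm{triv}}\cong fR_{\mathrm{triv}}f$ therefore identify the corners of $N_*\subset M_*$ by $e$ and by $f$ with $N_*\subset M_*$, compatibly with $\zeta$.
The map $\Ad v$ carries the relative commutants of $C_1p$ onto those of $C_2q$.
Disintegrating it, we obtain a measurable field $\theta_x\in\Aut(N_*\subset M_*)$, $x\in Y_1$, such that
$$(vyv^*)(\Phi(x))=\theta_x(y(x))\qquad\text{for }y\in eM_*e\ot L^\infty(Y_1).$$

Fix $j,k\in\Z$.
Let $Y$ be the set of $x\in Y_1$ such that $T_1^jx\in Y_1$ and $\Phi(T_1^jx)=T_2^k\Phi(x)$.
The element
$$b=u_2^{-k}\,v\,u_1^j\,(e\otimes1_Y)\,v^*\in N$$
commutes with $C_2$, and both of its supports equal $f\otimes1_{\Phi(Y)}$.
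It is thus a field of unitaries of $fN_*f\cong N_*$ over $\Phi(Y)$.
The identity $vu_1^j(e\otimes1_Y)=u_2^kbv$ gives
$$\theta_{T_1^jx}\circ\zeta^j=\zeta^k\circ\Ad b(\Phi(x))\circ\theta_x\qquad\text{for almost every }x\in Y.$$
By Lemma \ref{lem:degree}, $\ell(\theta_{T_1^jx})+j=k+\ell(\theta_x)$.

Define a measurable map on $Y_1$ by
$$\Psi(x)=T_2^{-\ell(\theta_x)}\Phi(x).$$
The last equality shows that $\Psi(T_1^jx)=T_2^j\Psi(x)$ for almost every $x\in Y_1$ with $T_1^jx\in Y_1$.
By ergodicity, $\Psi$ extends to a map $X_1\to X_2$ with $\Psi\circ T_1=T_2\circ\Psi$.
It induces the same bijection on orbits as $\Phi$, and it is bijective on each orbit because $T_1$ and $T_2$ are aperiodic.
It is non-singular, being piecewise a composition of $\Phi$ with powers of $T_1$ and $T_2$.
Hence it is measure preserving by ergodicity, and $T_1$ and $T_2$ are conjugate.
\end{proof}

\subsection{Examples}

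\subsubsection{Diagonal and Bisch-Haagerup planar algebras}
The diagonal planar algebra of a finitely generated group $G$ is a fixed point planar algebra.
So is the Bisch-Haagerup planar algebra of a group $G$ generated by two finite subgroups $H_1,H_2$ with trivial intersection \cite{BH96}; see \cite[Section 4.3]{Br16}.
Theorem \ref{theo:B} applies to both as soon as $G$ is non-amenable, with no assumption of rigidity or of free product structure.

\subsubsection{Biregular trees}
Let $\Ga$ be the tree with degrees $r^+,r^-\geqslant2$, and let $G=\Aut(\Ga)$.
Then $\Ql$ is irreducible of index $r^+r^-$ \cite[Section 4.3]{Br16}.
Theorem \ref{theo:A} and the known norm of this tree give
$$\|\Ga(\Ql)\|=\sqrt{r^+-1}+\sqrt{r^--1}.$$
This is smaller than $\delta=\sqrt{r^+r^-}$ unless $r^+=r^-=2$.
Theorem \ref{theo:B} applies in all other cases, starting at index $6$.

\subsubsection{Groups that are not totally disconnected}
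Take the Bisch-Haagerup graph of a group $G_0=\langle H_1,H_2\rangle$, replace each edge by $m\geqslant2$ parallel edges of the same weight, and put $G=U(\Pl_1^+)\rtimes G_0$.
Then $\Pl^G$ is an irreducible subfactor planar algebra of index $m^2|H_1||H_2|$.
It has a unique hyperfinite realization if and only if $G_0$ is amenable.

\begin{remark}\label{rem:TLJ}
Suppose that $\Pl^G$ is a Temperley-Lieb-Jones planar algebra with principal graph $A_\infty$.
Then $\|\Ga\|=2$ by Theorem \ref{theo:A}.
Since $G$ is transitive on $V^+$ and on $V^-$, the graph $\Ga$ is finite or is the bi-infinite line.
In both cases $\overline G$ is amenable, so $\delta=2$.
Our results therefore do not decide the uniqueness of hyperfinite $A_\infty$ subfactors of a given index larger than $4$, a question mentioned in \cite{BV15}.
\end{remark}

\begin{thebibliography}{FRW11}
\bibitem[AV16]{AV16} Y. Arano and S. Vaes, C$^*$-tensor categories and subfactors for totally disconnected groups, arXiv:1602.03047.
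\bibitem[BH96]{BH96} D. Bisch and U. Haagerup, Composition of subfactors: new examples of infinite depth subfactors, Ann. Sci. \'Ecole Norm. Sup. 29 (1996).
\bibitem[BNP07]{BNP07} D. Bisch, R. Nicoara and S. Popa, Continuous families of hyperfinite subfactors with the same standard invariant, Internat. J. Math. 18 (2007).
\bibitem[Br16]{Br16} A. Brothier, On fixed point planar algebras, arXiv:1603.01205.
\bibitem[BV15]{BV15} A. Brothier and S. Vaes, Families of hyperfinite subfactors with the same standard invariant and prescribed fundamental group, J. Noncommut. Geom. 9 (2015).
\bibitem[Bu10]{Bu10} R. D. Burstein, Automorphisms of the bipartite graph planar algebra, J. Funct. Anal. 259 (2010).
\bibitem[Co75]{Co75} A. Connes, Sur la classification des facteurs de type II, C. R. Acad. Sci. Paris 281 (1975).
\bibitem[Co76]{Co76} A. Connes, Classification of injective factors, Ann. of Math. 104 (1976).
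\bibitem[FRW11]{FRW11} M. Foreman, D. Rudolph and B. Weiss, The conjugacy problem in ergodic theory, Ann. of Math. 173 (2011).
\bibitem[Hj01]{Hj01} G. Hjorth, On invariants for measure preserving transformations, Fund. Math. 169 (2001).
\bibitem[Jo83]{Jo83} V. F. R. Jones, A converse to Ocneanu's theorem, J. Operator Theory 10 (1983).
\bibitem[Jo99]{Jo99} V. F. R. Jones, Planar algebras, I, arXiv:math/9909027.
\bibitem[Jo00]{Jo00} V. F. R. Jones, The planar algebra of a bipartite graph, in Knots in Hellas '98, World Scientific, 2000.
\bibitem[Ka93]{Ka93} Y. Kawahigashi, Centrally trivial automorphisms and an analogue of Connes's $\chi(M)$ for subfactors, Duke Math. J. 71 (1993).
\bibitem[PP86]{PP86} M. Pimsner and S. Popa, Entropy and index for subfactors, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).
\bibitem[PP88]{PP88} M. Pimsner and S. Popa, Iterating the basic construction, Trans. Amer. Math. Soc. 310 (1988).
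\bibitem[Po94]{Po94} S. Popa, Classification of amenable subfactors of type II, Acta Math. 172 (1994).
\bibitem[Po99]{Po99} S. Popa, Some properties of the symmetric enveloping algebra of a subfactor, with applications to amenability and property T, Doc. Math. 4 (1999).
\bibitem[Po06a]{Po06a} S. Popa, Some rigidity results for non-commutative Bernoulli shifts, J. Funct. Anal. 230 (2006).
\bibitem[Po06b]{Po06b} S. Popa, Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I, Invent. Math. 165 (2006).
\bibitem[Po23]{Po23} S. Popa, $W^*$-representations of subfactors and restrictions on the Jones index, Enseign. Math. 69 (2023).
\bibitem[PSV20]{PSV20} S. Popa, D. Shlyakhtenko and S. Vaes, Classification of regular subalgebras of the hyperfinite II$_1$ factor, J. Math. Pures Appl. 140 (2020).
\bibitem[SCW96]{SCW96} L. Saloff-Coste and W. Woess, Computing norms of group-invariant transition operators, Combin. Probab. Comput. 5 (1996).
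\bibitem[SW90]{SW90} P. M. Soardi and W. Woess, Amenability, unimodularity, and the spectral radius of random walks on infinite graphs, Math. Z. 205 (1990).
\bibitem[Sp21]{Sp21} P. Spaas, Stable decompositions and rigidity for products of countable equivalence relations, arXiv:2102.13216.
\bibitem[To21]{To21} R. Tomatsu, Centrally free actions of amenable C$^*$-tensor categories on von Neumann algebras, Comm. Math. Phys. 383 (2021).
\bibitem[Wa88]{Wa88} A. Wassermann, Coactions and Yang-Baxter equations for ergodic actions and subfactors, in Operator algebras and applications, Vol. 2, Cambridge Univ. Press, 1988.
\end{thebibliography}

\end{document}
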